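\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\bf On the optimal boundary regularity of embeddings of strictly pseudoconvex domains into balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal H\"older exponent in the Forstneri\v c--L\o w embedding theorem: for strictly pseudoconvex domains with $C^\beta$ boundary, $\beta\ge2$, it is $\beta/4$. When $\beta>2$, this exponent is attained for all such domains exactly when it is not an integer.
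\end{abstract}

\section{Introduction}

This paper concerns proper holomorphic maps from a bounded strictly pseudoconvex domain $\Omega\subset\C^n$, $n\ge2$, into a unit ball $\B^N$ of large dimension. By the work of Forstneri\v c [Fo1] and L\o w [Lo], if $\partial\Omega$ is of class $C^2$, then $\Omega$ embeds properly into some ball, and the embedding can be taken continuous on $\overline\Omega$. In general it cannot be taken $C^\infty$ on $\overline\Omega$, even if $\partial\Omega$ is real analytic ([Fo1], [Fa]). These results leave open how much regularity of the map can be obtained from a given regularity of the boundary.

We show that three quarters of the derivatives are lost. If $\partial\Omega$ is of class $C^\beta$, there is an embedding of class $C^\alpha(\overline\Omega)$ for each $\alpha<\beta/4$. For a generic domain of class $C^\beta$ no exponent above $\beta/4$ is possible, not even locally and not even if the target is the ball of $\ell^2$. For the $C^2$ domains of [Fo1] and [Lo] the critical exponent is therefore $1/2$, and all $C^\beta$ domains have Lipschitz embeddings if and only if $\beta>4$.

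The closest earlier result that we know is due to Stens\o nes [S], who constructed proper maps of positive codimension that are H\"older continuous with exponents below $1/6$. Other positive results change the target or the source. Forn\ae ss [Fn] embeds $\overline\Omega$ in a strictly convex domain that depends on $\Omega$, Lempert [Le] embeds domains with real analytic boundary in the ball of $\ell^2$, and Herrmann, Hsiao and Lamel [HHL] embed small perturbations of $\Omega$ smoothly in balls. For the equidimensional theory see [PSS].

As in [Fo1] and [Lo], our embedding is a sum of peak functions pointing in orthogonal directions. The iteration is modeled on those of Nash [N] and K\"all\'en [K] for isometric embeddings. Each correction is taken orthogonal to the spaces spanned by the derivatives of the previous map; spaces of this kind govern the reflection principle in positive codimension ([Fo2], [La]). The obstruction comes from applying CR vector fields to the identity $|F|^2=1$, as in the reflection principle, and from the quadratic size of a remainder, a device familiar from [CDS].

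The results are stated in Section 2, where we also construct the peak functions. The embedding theorem is proved in Section 3 and its sharpness in Section 4.

\section{Main results and preliminaries}

For a noninteger $\beta$, $C^\beta$ is the usual H\"older class. A holomorphic map $F$ on $\Omega$ is \emph{of class $\Lambda_\alpha$}, $\alpha>0$, if
$$|\nabla^rF(x)|\le C\dist(x,\partial\Omega)^{\alpha-r}$$
for one, and hence every, integer $r>\alpha$. By the Hardy--Littlewood lemma, this means $F\in C^\alpha(\overline\Omega)$ when $\alpha$ is not an integer. For an integer $\alpha$ it is the Zygmund class, which contains the holomorphic maps with $\nabla^\alpha F$ bounded. We use the same terms locally near a boundary point.

\begin{theorem}\label{A}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded strictly pseudoconvex domain with $C^\beta$ boundary, $\beta\ge2$. Assume that $0<\alpha<\beta/4$, or that $\alpha=\beta/4$ and $\beta>2$. Then for some $N$ there is a proper holomorphic embedding $F:\Omega\to\B^N$ of class $\Lambda_\alpha$ which is injective on $\overline\Omega$.
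\end{theorem}

Fix a ball $B\subset\C^n$, $n\ge 2$. Let $\mathcal D_\beta$ be the set of real $\rho\in C^\beta(\overline B)$ such that $\rho>0$ on $\partial B$, $d\rho\ne0$ on $M=\{\rho=0\}$, and $\Omega=\{\rho<0\}$ is strictly pseudoconvex. It is an open subset of a Banach space.

\begin{definition}
A \emph{local proper map} from $\Omega$ to $\Omega'$ at $p_0\in M$ is a holomorphic map $F:\Omega\cap U\to\Omega'$, where $U$ is a neighborhood of $p_0$, which is continuous on $\overline\Omega\cap U$ and sends $M\cap U$ into $\partial\Omega'$.
\end{definition}

\begin{theorem}\label{B}
Let $\beta\ge2$. For all $\rho$ in a residual subset of $\mathcal D_\beta$, the following hold at every point $p_0\in M$.
\begin{itemize}
\item[(a)] If $\alpha>\beta/4$, there is no local proper map of class $\Lambda_\alpha$ at $p_0$ into the unit ball of $\ell^2$, or into a strictly pseudoconvex domain with $C^\infty$ boundary in any $\C^N$.
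\item[(b)] If $\alpha=\beta/4$ is an integer, there is no local proper map $F$ at $p_0$ into the unit ball of $\ell^2$ with $\nabla^\alpha F$ bounded.
\end{itemize}
\end{theorem}

The two theorems have the following immediate consequences.

\begin{corollary}
Let $n\ge 2$, $\beta>2$ and $\alpha>0$. Every bounded strictly pseudoconvex domain in $\C^n$ with $C^\beta$ boundary has a proper holomorphic map of class $C^\alpha(\overline\Omega)$ into some ball if and only if either $\alpha<\beta/4$, or $\alpha=\beta/4$ is not an integer.
\end{corollary}

\begin{corollary}
Every bounded strictly pseudoconvex domain with $C^2$ boundary has a proper holomorphic embedding into a ball that is H\"older continuous with any prescribed exponent $\alpha<1/2$. There are domains arbitrarily $C^2$-close to $\B^n$ for which no $\alpha>1/2$ is possible.
\end{corollary}

\begin{remark}
We do not decide the single case $\beta=2$, $\alpha=1/2$. The dimension $N$ in Theorem \ref{A} depends on $\Omega$ and $\alpha$, and we do not try to minimize it.
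\end{remark}

We now fix some notation. Let $\rho$ be a $C^\beta$ defining function of $\Omega$, let $H_p$ be the complex tangent space of $M=\partial\Omega$ at $p$, and let $dS$ be the surface measure. For $x\in\C^n$ and $y\in M$ put
$$d(x,y)=|x-y|^2+|\partial\rho(y)(x-y)|,\qquad Q(y,t)=\{x\in\C^n:d(x,y)<t\}.$$
For $y,y'\in M$ we have $d(x,y)\le C(d(x,y')+d(y',y))$ and $d(y,y')\le Cd(y',y)$. The area of $M\cap Q(y,t)$ is comparable to $t^n$ for $0<t\le1$.

\emph{Adapted coordinates} at $p\in M$ are unitary affine coordinates $(z,w)\in\C^{n-1}\times\C$ centered at $p$, $w=u+iv$, in which $H_p=\{w=0\}$ and $\partial\rho/\partial v(p)<0$. In such coordinates $d(x,p)\asymp|z|^2+|w|$ on bounded sets. In a patch of fixed size, $M$ is a graph $v=\varphi_p(z,u)$, where $\varphi_p$ is of class $C^\beta$ uniformly in $p$ and vanishes to second order at $0$. We give weight $1$ to $z,\bar z$ and weight $2$ to $u,w$, and we write $\|(z,u)\|=(|z|^2+|u|)^{1/2}$.

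In the rest of this section and in Section 3, $\rho$ is taken strictly plurisubharmonic near $M$. Let
$$P_p(x)=-2\,\partial\rho(p)(x-p)-\sum_{j,l}\frac{\partial^2\rho}{\partial x_j\partial x_l}(p)(x_j-p_j)(x_l-p_l)$$
be its Levi polynomial. The functions $\Phi_p$ below are the standard support functions; see [R].

\begin{lemma}\label{peak}
There are $\kappa>0$ and holomorphic functions $\Phi_p$, $p\in M$, on a fixed neighborhood of $\overline\Omega$ with the following properties. Near $p$ we have $\Phi_p=P_p+O(|P_p|^2)$, uniformly in $p$. For large $\lambda$, the function $1+\lambda\Phi_p$ has no zeros on $\Omega_\lambda=\Omega\cup\bigcup_{y\in M}Q(y,\kappa/\lambda)$, and
\begin{equation}\label{pk}
|1+\lambda\Phi_p(x)|\ge c\,(1+\lambda d(y,p))\qquad\text{for } y\in M,\ x\in Q(y,\kappa/\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Choose $r_0>0$ so that $\Re P_p(x)\ge-\rho(x)+c|x-p|^2$ for $|x-p|\le2r_0$. Take $0<\epsilon<cr_0^2/2$ so small that $\Omega''=\{\rho<\epsilon\}$ is pseudoconvex. Let $\chi$ be a cutoff function supported in $B(p,2r_0)$ and equal to $1$ near $\overline{B(p,r_0)}$, and put $g=\chi P_p+1-\chi$. Then $\Re g\ge0$ and $|g|\asymp d(\cdot,p)$ on $\overline\Omega$, and $\Re g\ge c'>0$ on $\Omega''\setminus B(p,r_0)$.

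The form that equals $\bar\partial(1/g)$ outside $B(p,r_0)$ and $0$ inside is smooth and $\bar\partial$-closed on $\Omega''$, with bounds independent of $p$. By H\"ormander's $L^2$ theorem and interior estimates, it equals $\bar\partial G$, where $G$ and $\nabla G$ are uniformly bounded on a fixed neighborhood of $\overline\Omega$. After subtracting a constant, $\Re G\le-1$ there. Put
$$\Phi_p=g/(1-Gg)=(1/g-G)^{-1}.$$
On $\overline\Omega$ we have $|1-Gg|\ge|g|$, and $|1-Gg|\ge1/2$ where $g$ is small. So $|1-Gg|$ is bounded below on a fixed neighborhood of $\overline\Omega$, and $\Phi_p$ is holomorphic and uniformly bounded there. On $\overline\Omega$ it satisfies $\Re\Phi_p\ge0$ and $|\Phi_p|\asymp d(\cdot,p)$. This proves \eqref{pk} for $x=y$.

Since $\partial\Phi_p(y)=-2\partial\rho(y)+O(|y-p|)$, for $x\in Q(y,\kappa/\lambda)$ we get
$$\lambda|\Phi_p(x)-\Phi_p(y)|\le C\lambda\big(d(x,y)+\sqrt{d(x,y)d(y,p)}\big)\le C\sqrt\kappa\,(1+\lambda d(y,p)).$$
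Thus \eqref{pk} holds if $\kappa$ is small.
\end{proof}

\section{Proof of Theorem \ref{A}}

Fix an integer $k>8\alpha$ and put $m=n+k$. We will choose parameters $A,h,R,N,\lambda_0$, in this order. Constants denoted by $C$ or $c$ depend only on $\rho$, $\alpha$ and $k$.

Let $0<h\le1$ and let $\lambda$ be large. Choose a maximal family of pairwise disjoint sets $M\cap Q(p_i,h/\lambda)$, and a partition of $M$ into Borel sets $M_i\subset Q(p_i,Ch/\lambda)$. For $p\in M$ and $R\ge1$, at most $C(R/h)^n$ indices satisfy $\lambda d(p,p_i)\le R$. Therefore, for $s>n$,
\begin{equation}\label{tail}
\sum_{\lambda d(p,p_i)>R}(1+\lambda d(p,p_i))^{-s}\le C_s\,h^{-n}R^{n-s}.
\end{equation}
Put $\psi_i=(1+\lambda\Phi_{p_i})^{-m}$. Let $\mathcal L_p$ be the Levi form of $\rho$ on $H_p$, let $b_p=|\nabla\rho(p)|$, and define a continuous positive function $\vartheta$ on $M$ by
$$\vartheta(p)^{-1}=\int_{H_p\times\R}|1+\mathcal L_p(z,z)+ib_pu|^{-2m}\,dz\,du .$$
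For a bounded Borel function $f$ on $M$ and $x,p\in M$ set
$$Tf(x)=\sum_i|\psi_i(x)|^2\,\lambda^n\!\int_{M_i}f\vartheta\,dS,\qquad \|f\|_p=\sup_{y\in M}\frac{|f(y)|}{(1+\lambda d(y,p))^{k/2}}.$$
Given adapted coordinates at $p$, let $\xi=(\sqrt\lambda\,z,\lambda u)$ be the rescaled coordinate on $M$. For a polynomial $\Pi$, let $\widehat\Pi$ be the function on $M$ equal to $\Pi(\xi)$ in the coordinate patch and to $0$ elsewhere.

\begin{lemma}\label{T}
We have $\|Tf\|_p\le C\|f\|_p$ and $\sup|Tf|\le C\sup|f|$. For each $\epsilon>0$ there is $h>0$ such that, for all large $\lambda$, all $p\in M$ and all monomials $\Pi$ of weight less than $k$,
$$|(I-T)1(p)|\le\epsilon,\qquad |(I-T)^k\widehat\Pi(p)|\le\epsilon .$$
\end{lemma}

\begin{proof}
By \eqref{pk}, the kernel of $T$ is at most $C\lambda^n(1+\lambda d(x,y))^{-2m}$. Also, $1+\lambda d(y,p)\le C(1+\lambda d(x,y))(1+\lambda d(x,p))$. As $2m>n+k/2$, the first two estimates follow.

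For the rest, it suffices to show that both quantities tend to $0$ along any sequence in which $h\to0$, $\lambda\to\infty$, and the points $p$ and their adapted coordinates converge. The functions $\lambda\rho(z/\sqrt\lambda,w/\lambda)$ then converge in $C^2_{\rm loc}$ to
$$\Re(ibw+q(z))+\mathcal L(z,z),$$
where $q$ is a holomorphic quadratic form. On the zero set of this function use the coordinates $z$ and $\tau=bu+\Im q(z)$; this change preserves weights. The Levi polynomial at $(z',\tau')$, evaluated at $(z,\tau)$, is
$$\mathcal L(z-z',z-z')-i\big(\tau-\tau'+2\Im\mathcal L(z,z')\big).$$
By Lemma \ref{peak}, and since the cells $M_i$ shrink to points after rescaling, the rescaled kernel of $T$ converges locally uniformly to the kernel of
$$T_0f(z,\tau)=\int f\big(z+\zeta,\ \tau+2\Im\mathcal L(z,\zeta)+s\big)\,\Gamma(\zeta,s)\,d\zeta\,ds .$$
Here $\Gamma$ is a multiple of $|1+\mathcal L(\zeta,\zeta)+is|^{-2m}$, and $\int\Gamma=1$ by the choice of $\vartheta$. Hence $T_01=1$, and $I-T_0$ lowers the weight of every polynomial of weight less than $k$. So $(I-T_0)^k$ annihilates these polynomials.

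Suppose that $\|f\|_p$ stays bounded along the sequence and that the rescalings of $f$ converge locally uniformly to a continuous function $f_0$. By the bound on the kernel and dominated convergence, the rescalings of $Tf$ converge locally uniformly to $T_0f_0$. Applying this once to $1$, and $k$ times starting from $\widehat\Pi$, finishes the proof.
\end{proof}

For large numbers $A$ and $\lambda_0$ put
$$\lambda_j=A^j\lambda_0,\qquad \delta_j=A^{-2\alpha j}\qquad(j\ge-1).$$
We will construct holomorphic maps $f_j:\Omega_{\lambda_j}\to\C^N$, $j\ge 0$, with partial sums $F_q=f_0+\dots+f_q$, such that for all $p\in M$
\begin{align}
\big|1-|F_q(p)|^2-\delta_q\big|&\le\delta_q/2,\label{I1}\\
|f_j(x)|&\le C_0\sqrt{\delta_{j-1}}&&\text{for }x\in Q(p,\kappa/\lambda_j),\ 0\le j\le q,\label{I2}\\
|\langle f_j(x),F_{j-1}(y)\rangle|&\le\delta_j/16&&\text{for }x,y\in Q(p,\kappa/\lambda_j),\ 1\le j\le q.\label{I3}
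\end{align}
The constant $C_0\ge1$ depends only on $\rho,\alpha,k$ and is specified in \eqref{size} below. We start with $f_0(x)=(\epsilon_0x,0)\in\C^n\times\C^{N-n}$, where $\epsilon_0>0$ is so small that $|f_0|^2\le1/2$ near $\overline\Omega$.

Assume that \eqref{I1}--\eqref{I3} hold for some $q$. Put $\lambda=\lambda_{q+1}$ and
$$e=(1-|F_q|^2-\delta_{q+1})/\delta_q\quad\text{on }M.$$
For large $A$ we have $1/4\le e\le3/2$. The next lemma is the place where the relation between $\alpha$ and $\beta$ is used.

\begin{lemma}\label{defect}
Let $A$ be large, and let $\lambda_0$ be large depending on $A$ but not on $q$. Then for each $p\in M$ there is a polynomial $\Pi$ of weight less than $k$, with coefficients bounded by $C$, such that
$$\|e-\widehat\Pi\|_p\le CA^{-k/4},\qquad\|e-e(p)\|_p\le CA^{-1/4}.$$
\end{lemma}

\begin{proof}
We have $|F_q(x)|^2=\sum_{j=0}^qK_j(x,x)$, where $F_{-1}=0$ and
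$$K_j(x,y)=\langle f_j(x),f_j(y)\rangle+\langle f_j(x),F_{j-1}(y)\rangle+\langle F_{j-1}(x),f_j(y)\rangle .$$
The function $K_j$ is holomorphic in $(x,\bar y)$. By \eqref{I2} and \eqref{I3}, $|K_j|\le C\delta_{j-1}$ for $x,y\in Q(p,\kappa/\lambda_j)$.

Let $\tilde\varphi$ be the Taylor polynomial of $\varphi_p$ of degree $\lfloor\beta\rfloor$. For $x=(z,u+i\varphi_p(z,u))\in M$ put $\tilde x=(z,u+i\tilde\varphi(z,u))$. We first consider the points with $\|\xi\|\le A^{1/4}$. For these, $\|(z,u)\|^2\le A^{-1/2}/\lambda_q$. Hence $|x-\tilde x|\le\omega\lambda_q^{-\beta/2}$, where $\omega\le C$, and where $\omega\to0$ as $\lambda_0\to\infty$ if $\beta=2$. The Cauchy estimates in $w$ give
\begin{align*}
\frac1{\delta_q}\sum_{j=0}^q|K_j(x,x)-K_j(\tilde x,\tilde x)|&\le\frac{C\omega\lambda_q^{-\beta/2}}{\delta_q}\sum_{j=0}^q\delta_{j-1}\lambda_j\\
&=CA^{2\alpha}\omega\,\lambda_0^{1-\beta/2}\sum_{j=0}^qA^{(1-2\alpha)j+(2\alpha-\beta/2)q}.
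\end{align*}
If $\beta>2$ and $\alpha\le\beta/4$, the $j$th term of the last sum is at most $A^{(1-\beta/2)j}$. If $\beta=2$ and $\alpha<1/2$, it equals $A^{(1-2\alpha)(j-q)}$. In both cases the whole expression tends to $0$ as $\lambda_0\to\infty$, uniformly in $p$ and $q$. We take $\lambda_0$ so large that it is at most $A^{-k/4}$.

As a function of $(\Re z,\Im z,u)$, the term $K_j(\tilde x,\tilde x)$ extends holomorphically to the polydisc with radii $c\lambda_j^{-1/2}$ in the first $2n-2$ variables and $c\lambda_j^{-1}$ in the last. It is bounded there by $C\delta_{j-1}$. So it differs from its Taylor polynomial of weight less than $k$ by at most $C\delta_{j-1}\lambda_j^{k/2}\|(z,u)\|^k$. The sum of these errors is at most
$$C\delta_{q-1}\lambda_q^{k/2}\|(z,u)\|^k=C\delta_qA^{2\alpha-k/2}\|\xi\|^k\le C\delta_qA^{-k/4}\|\xi\|^k .$$
We obtain a polynomial $\Pi$ of weight less than $k$ with $\Pi(0)=e(p)$ and
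$$|e-\Pi(\xi)|\le CA^{-k/4}(1+\|\xi\|^k)\qquad\text{for }\|\xi\|\le A^{1/4}.$$
In particular $|\Pi|\le C$ on this set, so its coefficients of weight $l$ are at most $CA^{-l/4}$. At all other points of $M$ we have $\lambda d(\cdot,p)\ge cA^{1/2}$, and there both $|e|$ and $|\widehat\Pi|$ are at most $CA^{-k/4}(\lambda d(\cdot,p))^{k/2}$. This proves the first estimate. The second follows from the first and the bound on the coefficients.
\end{proof}

\begin{lemma}\label{step}
The parameters $A,h,R,N,\lambda_0$ can be chosen, independently of $q$, so that there is a map $f_{q+1}$ with values in $\{0\}\times\C^{N-n}$ for which \eqref{I1}--\eqref{I3} hold with $q+1$ in place of $q$.
\end{lemma}

\begin{proof}
Take $h$ from Lemma \ref{T} with $\epsilon=A^{-k/4}$. Lemmas \ref{T} and \ref{defect} give, on all of $M$,
$$|(I-T)e|\le CA^{-1/4},\qquad|(I-T)^ke|\le CA^{-k/4}.$$
Put $a=\sum_{l=0}^{k-1}(I-T)^le$. Then $|a-e|\le CA^{-1/4}$, so $0<a\le2$ if $A$ is large. Moreover,
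\begin{equation}\label{Ta}
|Ta-e|=|(I-T)^ke|\le CA^{-k/4}.
\end{equation}
Define $c_i\ge0$ by $c_i^2=\delta_q\lambda^n\int_{M_i}a\vartheta\,dS$. Then
$$c_i^2\le C\delta_qh^n,\qquad \sum_ic_i^2|\psi_i|^2=\delta_qTa\quad\text{on }M.$$

Choose $R$ so large that $\eta:=h^{-n/2}R^{-k/2}\le A^{-k/4}$. Say that an index $i$ is \emph{near} $p\in M$ if $\lambda d(p,p_i)\le R$, and \emph{far} otherwise. We may assume that $i$ is near every point of $M_i$. Call two indices \emph{neighbors} if they are near a common point. Each index is its own neighbor and has at most $C(R/h)^n$ neighbors. Put
$$V_j=\operatorname{Span}_\C\{\partial^\gamma F_q(p_j):|\gamma|<k\}\subset\C^N .$$
If $N>C(R/h)^n$ with a suitable $C$, we can choose unit vectors $v_i\in\{0\}\times\C^{N-n}$, one after another, so that $v_i\perp V_j$ for all neighbors $j$ of $i$, and $v_i\perp v_j$ for all neighbors $j\ne i$. Define
$$f_{q+1}=\sum_ic_i\psi_iv_i .$$

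Fix $p\in M$ and $x,y\in Q(p,\kappa/\lambda)$. Write $f_{q+1}=f'+f''$, where $f'$ is the sum over the indices near $p$. Put $\omega_i=(1+\lambda d(p,p_i))^{-1}$, so that $|\psi_i(x)|\le C\omega_i^m$ by \eqref{pk}. By \eqref{tail},
\begin{equation}\label{far}
|f''(x)|\le C\sum_{i\text{ far}}c_i\,\omega_i^{m-k/2}\le C\eta\sqrt{\delta_q}.
\end{equation}
The vectors $v_i$ occurring in $f'$ are orthonormal, so $|f'(x)|^2=\sum_{i\text{ near}}c_i^2|\psi_i(x)|^2\le C\delta_q$. It follows that
\begin{equation}\label{size}
|f_{q+1}(x)|\le C_0\sqrt{\delta_q},\qquad\big||f_{q+1}(p)|^2-\delta_qTa(p)\big|\le C\eta\,\delta_q .
\end{equation}
This defines $C_0$. There is no circularity, since \eqref{size} uses only the bounds $0<a\le2$ and $\eta\le1$. Thus \eqref{I2} holds for $j=q+1$.

Let $l\le q$. We claim that $f_l(y)$ differs from the Taylor polynomial of $f_l$ of weight less than $k$, in adapted coordinates at $p_j$, by at most $C\sqrt{\delta_{l-1}}\,(\lambda_ld(y,p_j))^{k/2}$. If $\lambda_ld(y,p_j)\le c$, this is the Cauchy estimate for the remainder. Otherwise we bound $f_l(y)$ by \eqref{I2}, and each term of the polynomial by the Cauchy estimates. The sum of these polynomials over $l\le q$ takes its values in $V_j$. Hence
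$$\dist(F_q(y),V_j)\le C\sqrt{\delta_{q-1}}\,(\lambda_qd(y,p_j))^{k/2}\le CA^{\alpha-k/2}\sqrt{\delta_q}\,\omega_j^{-k/2}.$$
Let $j$ be the index with $p\in M_j$. Then $\omega_j\ge c$ and $f'(x)\perp V_j$. For the far indices we use $v_i\perp V_i$ and \eqref{far}. The result is
$$|\langle f_{q+1}(x),F_q(y)\rangle|\le CA^{\alpha-k/2}(1+\eta)\,\delta_q .$$
Since $k/2>3\alpha$, this is at most $\delta_{q+1}/16$ for large $A$, which proves \eqref{I3}.

Finally, on $M$,
$$1-|F_{q+1}|^2-\delta_{q+1}=\delta_qe-|f_{q+1}|^2-2\Re\langle f_{q+1},F_q\rangle .$$
By \eqref{Ta}, \eqref{size} and \eqref{I3}, the absolute value of this is at most $CA^{-k/4}\delta_q+\delta_{q+1}/8$. Since $k/4>2\alpha$, we get \eqref{I1} for large $A$. All the conditions imposed on $A$ involve only $\rho,\alpha,k$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{A}.} The set $\Omega_{\lambda_j}$ contains the $c/\lambda_j$-neighborhood of $\overline\Omega$. By \eqref{I2} and the maximum principle, $|f_j|\le C'\lambda_j^{-\alpha}$ on it, with $C'$ independent of $j$. So $F=\sum_jf_j$ converges uniformly on $\overline\Omega$, and $|F|=1$ on $M$ by \eqref{I1}. The first $n$ components of $F$ are $\epsilon_0x$. Hence $F$ is an immersion of $\Omega$, it is injective on $\overline\Omega$, and $|F|<1$ in $\Omega$ by the maximum principle. For an integer $r>\alpha$, the Cauchy estimates give
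$$|\nabla^rF(x)|\le C''\sum_j\lambda_j^{-\alpha}\big(\dist(x,M)+\lambda_j^{-1}\big)^{-r}\le C'''\dist(x,M)^{\alpha-r}.$$
Thus $F$ is of class $\Lambda_\alpha$. \qed

\section{Proof of Theorem \ref{B}}

We will show that a regular proper map forces $M$ to oscillate less, in complex tangential directions, than a typical hypersurface of class $C^\beta$. Fix $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\chi(0)=1$. For $0<\theta<1$ and large $\mu$ put
$$t=\mu^{\theta-2},\qquad\nu=\mu\sqrt t=\mu^{\theta/2}.$$
For $p\in M$, $\xi\in H_p$ with $1/2\le|\xi|\le1$, and a function $g$ defined near $p$, let
$$I(g;p,\xi,\mu)=t^{1-n}\int_{H_p}g(p+\zeta)\,\chi(|\zeta|^2/t)\,e^{i\mu\Re\langle\zeta,\xi\rangle}\,d\zeta ,$$
and let $I_\theta(\rho,p,\mu)=\max_\xi|I(\rho;p,\xi,\mu)|$. If $g$ is smooth, integration by parts shows that $I(g;p,\xi,\mu)=O(\nu^{-K})$ for every $K$. The constants depend only on $K$ and on bounds for the derivatives of $g$.

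\begin{proposition}\label{nec}
Let $\rho\in\mathcal D_\beta$ and $p_0\in M$. If there is a map $F$ of the kind described in part (a), respectively (b), of Theorem \ref{B}, then $p_0$ has a neighborhood $U$ such that for all small $\theta$ the following holds.
\begin{itemize}
\item[(a)] $I_\theta(\rho,p,\mu)\le\mu^{-\beta-\theta}$ for all $p\in M\cap U$ and all large $\mu$.
\item[(b)] The series $\sum_j2^{j\beta}\int_{M\cap U}I_\theta(\rho,p,2^j)\,dS(p)$, taken over large $j$, converges.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases $F$ is of class $\Lambda_\alpha$ with $\alpha>1/2$. Let $\rho'$ be a smooth plurisubharmonic defining function of the target near $F(p_0)$. For the ball take $\rho'(Z)=|Z|^2-1$. Put $\varrho=\rho'\circ F$. We work near $p_0$. Constants may depend on $F$ and $\theta$, but not on $p$, $\xi$ or $\mu$.

\medskip
\emph{Step 1: comparison of $\varrho$ and $\rho$.} Choose $0<\gamma<\min(1,2\alpha-1)$ and write $\delta=\dist(\cdot,M)$. Then $|\nabla^jF|\le C\delta^{(1+\gamma)/2-j}$ for $j=1,2$. As $F$ is holomorphic, $\Delta\varrho$ is quadratic in $\nabla F$, and
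$$0\le\Delta\varrho\le C\delta^{\gamma-1},\qquad|\nabla\Delta\varrho|\le C\delta^{\gamma-2},\qquad\varrho\in W^{1,2}.$$
Integrating in a fixed transversal direction $v$, we can write $\Delta\varrho=\partial f/\partial v$ with $|\nabla f|\le C\delta^{\gamma-1}$. So $f$ is of class $C^\gamma$ up to $M$. A $W^{1,2}$ solution of such an equation which vanishes on a $C^{1,\gamma}$ portion of the boundary is of class $C^{1,\gamma}$ up to that portion [GT, Corollary 8.36]. Thus $\varrho\in C^{1,\gamma}$. By the Hopf lemma its normal derivative does not vanish. Therefore, on $\overline\Omega$ near $p_0$,
\begin{equation}\label{factor}
\varrho=E\rho,\qquad E\in C^\gamma,\quad E\ge c>0.
\end{equation}

\emph{Step 2: a smooth hypersurface inside $\Omega$.} Take adapted coordinates at $p$ in which $\Re\langle\zeta,\xi\rangle=|\xi|\Re z_1$. Let $\tilde\rho$ be the Taylor polynomial of $\rho$ at $p$ of degree $\lfloor\beta\rfloor$. For $|x-p|\le2\sqrt t$,
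\begin{equation}\label{taylor}
|\rho-\tilde\rho|\le C_1t^{\beta/2},\qquad|\nabla(\rho-\tilde\rho)|\le Ct^{(\beta-1)/2}.
\end{equation}
Put $s=2C_1t^{\beta/2}$. Let $\Sigma$ be the piece of $\{\tilde\rho=-s\}$ near $p$ that lies over the box $|z|^2\le t$, $|u|\le t$. It is a graph $v=\Theta(z,u)$ with $\Theta=O(t)$, $\nabla\Theta=O(\sqrt t)$ and uniformly bounded derivatives of each order. On $\Sigma$ we have $-3s/2\le\rho\le-s/2$, so $\Sigma\subset\Omega$. For a function $g$ on $\Sigma$ put
$$J(g)=t^{-n}\int g\;\chi(|z|^2/t)\,\chi(u/t)\,e^{i\mu|\xi|\Re z_1}\,dz\,du .$$
By \eqref{factor} and \eqref{taylor}, on $\Sigma$ we have
$$\varrho=E(p)\big(\rho(z,0)-\tilde\rho(z,0)-s\big)+O(t^{(\beta+\gamma)/2}).$$
The polynomial $\tilde\rho(z,0)+s$ contributes $O(\nu^{-K})$ to $J$ for every $K$. Hence
\begin{equation}\label{IJ}
|I(\rho;p,\xi,\mu)|\le C|J(\varrho)|+Ct^{(\beta+\gamma)/2}.
\end{equation}

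The CR vector field
$$L=\frac{\partial}{\partial\bar z_1}-\frac{i\Theta_{\bar z_1}}{1+i\Theta_u}\frac{\partial}{\partial u}$$
on $\Sigma$ annihilates holomorphic functions and multiplies the exponential in $J$ by $i\mu|\xi|/2$. Call a function on $\Sigma$ \emph{tame} if its derivatives of each order in the variables $(z/\sqrt t,u/t)$ are uniformly bounded. The field $\sqrt t\,L$ has tame coefficients in these variables. Repeated integration by parts with $L$ or $\overline L$ therefore gives
\begin{equation}\label{kill}
J(Gg)=O(\nu^{-K}),\qquad J(\overline Gg)=O(\nu^{-K})\qquad\text{for every }K,
\end{equation}
whenever $G$ is bounded and holomorphic and $g$ is tame. The same holds for pairings of vector valued functions.

\medskip
\emph{Step 3: proof of (a).} Let $r=\lfloor\alpha\rfloor+1$. Choose a polydisc $\{|z|<2\sqrt t,\ |w|<2Ct\}$ with $|w|\le Ct$ on $\Sigma$. If $C_2$ is large and $\tau_0=C_2t$, the translate of this polydisc by $(0,i\tau_0)$ lies in $\Omega$, at distance at least $t$ from $M$. Therefore
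$$F_*(z,w)=\sum_{j<r}\frac{(-i\tau_0)^j}{j!}\,\partial_w^jF(z,w+i\tau_0)$$
is holomorphic and uniformly bounded on the polydisc, and so it is tame on $\Sigma$. By Taylor's formula, on $\Sigma$,
\begin{equation}\label{rem}
F-F_*=\int_0^{\tau_0}G_\tau\,\frac{d\tau}\tau,\qquad G_\tau(z,w)=\frac{(-i\tau)^r}{(r-1)!}\,\partial_w^rF(z,w+i\tau).
\end{equation}
Here $|G_\tau|\le C\tau^\alpha$, so $|F-F_*|\le Ct^\alpha$. Now
$$\varrho=\rho'(F_*)+2\Re\big(\partial\rho'(F_*)(F-F_*)\big)+O(|F-F_*|^2),$$
and \eqref{kill} applies to the first two terms. It follows from \eqref{IJ} that
$$I_\theta(\rho,p,\mu)\le C\big(t^{2\alpha}+t^{(\beta+\gamma)/2}\big).$$
If $\alpha>\beta/4$, both exponents exceed $\beta/2$. As $t=\mu^{\theta-2}$, (a) follows for small $\theta$.

\medskip
\emph{Step 4: proof of (b).} Now $\beta=4\alpha\ge4$ and $r=\alpha+1$. For small $\theta$ we have $s\le\mu^{-2}$ and $t^{(\beta-1)/2}\le\mu^{-1}$. The remainder in the expansion of $\varrho$ is exactly $|F-F_*|^2$. The part of the integral \eqref{rem} with $\tau<s$ contributes $O(s^\alpha t^\alpha)=O(\mu^{-\beta-\theta})$ to this square. Thus
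\begin{equation}\label{double}
|I(\rho;p,\xi,\mu)|\le C\int_s^{\tau_0}\!\!\int_s^{\tau_0}|J(\langle G_\tau,G_{\tau'}\rangle)|\,\frac{d\tau}\tau\frac{d\tau'}{\tau'}+C\mu^{-\beta-\theta}.
\end{equation}
For $y\in M$ and a large constant $C_3$ define
$$\mathcal M(y,\tau)=\tau\sup\{|\nabla^rF(x)|:x\in\Omega\cap Q(y,C_3\tau),\ \delta(x)\ge\tau/C_3\}.$$
Since $\nabla^\alpha F$ is bounded and holomorphic, Green's formula applied to $|\nabla^\alpha F|^2$ shows that $\int|\nabla^rF|^2\delta\,dV<\infty$ near $p_0$. The mean value inequality on polydiscs of volume $c\tau^{n+1}$ bounds $\mathcal M(y,\tau)^2$ by $C\tau^{1-n}$ times the integral of $|\nabla^rF|^2$ over $\Omega\cap Q(y,C\tau)\cap\{\delta\ge\tau/C\}$. By Fubini's theorem, for a neighborhood $U_1$ of $p_0$ and some $\tau_1>0$,
\begin{equation}\label{LP}
\int_0^{\tau_1}\!\!\int_{M\cap U_1}\mathcal M(y,\tau)^2\,dS(y)\,\frac{d\tau}\tau<\infty .
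\end{equation}

Let $x\in\Sigma$, and let $y\in M$ have the same coordinates $(z,u)$. Then $|G_\tau(x)|\le C\tau^\alpha\mathcal M(y,\tau)$ for $s\le\tau\le\tau_0$. We claim that
\begin{equation}\label{LG}
|\overline L^{\,j}G_\tau(x)|\le C_j\,\tau^{\alpha-j/2}\mathcal M(y,\tau)\qquad\text{for }\mu^{-2}\le\tau\le\tau_0 .
\end{equation}
On holomorphic functions $\overline L$ acts as $\partial_{z_1}+(\overline Lw)\partial_w$, and $\overline Lw$ has bounded derivatives. Let $X$ be this field with its coefficient frozen at $x$. Then $\overline L^{\,j}G_\tau(x)$ is a sum of bounded multiples of $X^{j_1}\partial_w^{j_2}G_\tau(x)$ with $j_1+2j_2\le j$. Since $X\tilde\rho(x)=0$, \eqref{taylor} gives
$$|X\rho(x+(0,i\tau))|\le C(t^{(\beta-1)/2}+\tau)\le C\sqrt\tau .$$
So the bidisc centered at $x+(0,i\tau)$, with radii $c\sqrt\tau$ in the direction $X$ and $c\tau$ in the direction $\partial_w$, lies in the set that defines $\mathcal M(y,\tau)$. The Cauchy estimates give \eqref{LG}.

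By symmetry, assume $\tau\le\tau'$ in \eqref{double}. If $\tau'\ge\mu^{-2}$, integrate by parts $2K$ times with $L$, where $K=2\alpha+1$. The field $L$ annihilates $G_\tau$. By \eqref{LG}, and since $\tau'\le C_2t$, each integration gains a factor $C(\mu\sqrt{\tau'})^{-1}$. In all cases,
$$|J(\langle G_\tau,G_{\tau'}\rangle)|\le C\min\{1,(\mu^2\tau')^{-K}\}\,\frac{(\tau\tau')^\alpha}{t^n}\int_{M\cap Q(p,Ct)}\mathcal M(y,\tau)\mathcal M(y,\tau')\,dS(y).$$
Bound the product in the integral by the sum of the squares, insert this in \eqref{double}, and integrate over $p$ in a smaller neighborhood $U$ of $p_0$. Since $\beta=4\alpha$, we find that $\mu^\beta\int_{M\cap U}I_\theta(\rho,p,\mu)\,dS(p)$ is at most
$$C\int_0^{\tau_1}\min\{\mu^2\tau,(\mu^2\tau)^{-1}\}\int_{M\cap U_1}\mathcal M(y,\tau)^2\,dS(y)\,\frac{d\tau}\tau+C\mu^{-\theta}.$$
The sum of the minimum over $\mu=2^j$ is bounded independently of $\tau$. So (b) follows from \eqref{LP}.
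\end{proof}

\noindent{\bf End of the proof of Theorem \ref{B}.} Let $V$ be a ball with rational center and radius whose double $2V$ is relatively compact in $B$. Let $\theta\in(0,1)$ be rational, and let $l$ be an integer so large that $I_\theta(\rho,p,\mu)$ is defined for $p\in2V$ and $\mu\ge l$. We consider countably many sets, indexed by $(V,\theta,l)$.

Let $\mathcal G$ consist of the $\rho\in\mathcal D_\beta$ for which either $M\cap\overline V=\emptyset$, or $I_\theta(\rho,p,\mu)>\mu^{-\beta-\theta}$ for some $p\in M\cap2V$ and some $\mu\ge l$. If $\beta/4$ is an integer, let $\mathcal G'$ consist of the $\rho\in\mathcal D_\beta$ for which either $M\cap\overline V=\emptyset$, or
\begin{equation}\label{Gp}
\sum_{j\ge l}2^{j\beta}\int_{M\cap2V}I_\theta(\rho,p,2^j)\,dS(p)>1 .
\end{equation}
These sets are open, by the implicit function theorem. If $\rho$ belongs to all of them, the conclusions of Proposition \ref{nec} fail at every point of $M$. It remains to prove that they are dense.

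Let $\rho_0\in\mathcal D_\beta$ vanish at some $p\in\overline V$, and let $\xi\in H_p$ be a unit vector. The function
$$g(x)=\mu^{-\beta}\chi(|x-p|^2/t)\big(\cos(\mu\Re\langle x-p,\xi\rangle)-1\big)$$
has $C^\beta$ norm bounded independently of $\mu$, and it vanishes to second order at $p$. So $\rho_0$ and $\rho_0+\epsilon g$ have the same complex tangent space at $p$. Moreover $|I(g;p,\xi,\mu)|\ge c\mu^{-\beta}$ for large $\mu$. Hence, for any small $\epsilon>0$ and large $\mu$, at least one of $\rho_0$ and $\rho_0+\epsilon g$ lies in $\mathcal G$. Thus $\mathcal G$ is dense.

For $\mathcal G'$ the number $\beta$ is an integer, so we may assume that $\rho_0$ is smooth. Again let $\rho_0(p_1)=0$ with $p_1\in\overline V$. Fix a unit vector $\xi_1\in H_{p_1}$ and put $\tau(x)=\Re\langle x,\xi_1\rangle$. Let $\mu_1<\dots<\mu_D$ be rapidly increasing powers of $2$ with $\mu_1\ge2^l$. We use the classical imaginary Riesz product
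$$g(\tau)=\Im\prod_{j=1}^D\Big(1+\frac{i\cos\mu_j\tau}{\sqrt D}\Big)=\frac1{\sqrt D}\sum_{j=1}^DR_j(\tau)\cos\mu_j\tau,$$
where $R_j$ is the real part of the product of the first $j-1$ factors. We have $|g|\le2$ and $|R_j|\le2$, and $R_j$ has period $2\pi/\mu_1$ and mean $1$. Let $f_j$ be the periodic function of mean $0$ whose derivative of order $\beta$ is $D^{-1/2}R_j\cos\mu_j\tau$. Put
$$\rho=\rho_0+\epsilon\sum_{j=1}^Df_j(\tau(x)).$$
Then $\|\rho-\rho_0\|_{C^\beta}\le C\epsilon$, with $C$ independent of $D$. For small $\epsilon$, the zero set $M$ of $\rho$ contains a piece $W\subset2V$ near $p_1$, of size independent of $\epsilon$ and $D$, on which $\tau$ is one of the coordinates. We may also assume that for $p\in W$ the orthogonal projection $\xi(p)$ of $\xi_1$ onto $H_p$ has length at least $1/2$.

Choose the $\mu_j$ one after another. As $\mu_j\to\infty$ with $\mu_1,\dots,\mu_{j-1}$ fixed,
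$$f_j=D^{-1/2}\mu_j^{-\beta}\big(R_j\cos\mu_j\tau+o(1)\big)$$
uniformly. The smooth functions $\rho_0,f_1,\dots,f_{j-1}$ contribute $o(\mu_j^{-\beta})$ to $I(\rho;p,\xi(p),\mu_j)$, uniformly in $p$ and $H_p$. The later functions $f_{j'}$ are $O(\mu_{j'}^{-\beta})$, and are negligible if the later frequencies are large. We can therefore arrange that, for all $j$ and all $p\in W$,
$$\mu_j^\beta\,I_\theta(\rho,p,\mu_j)\ge c\,\epsilon D^{-1/2}\big(|R_j(\tau(p))|-D^{-1}\big).$$
Since $R_j$ has mean $1$ and small period, $\int_W|R_j(\tau(p))|\,dS(p)\ge c'>0$, with $c'$ independent of $j$ and $D$. For large $D$ the left side of \eqref{Gp} is thus at least $c''\epsilon\sqrt D>1$. So $\mathcal G'$ is dense, and Theorem \ref{B} follows from Baire's theorem. \qed

\end{document}
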